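# The minimax rate for estimating the quadratic Wasserstein cost between smooth densities

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the minimax exponent for estimating $W_2^2(f,g)$ from samples of two $s$-Hölder densities on the $d$-dimensional torus that are bounded away from zero. There are four regimes. The upper and lower bounds match up to constants in three of them, and up to a power of $\log n$ in the fourth. The rate is polynomially faster than the best known rate whenever the latter is slower than $n^{-1/2}$. The rate $n^{-1/2}$ is attainable if and only if $d\le\min\{8+4s,\ 6+6s,\ 4+6s+4s^2\}$.

## 1. Introduction

Fix $s>0$ and $M>1$. Let $\mathcal D$ be the set of probability densities $f$ on $\mathbb T^d=\mathbb R^d/\mathbb Z^d$ with $f\ge 1/M$ and $\|f\|_{C^s}\le M$. For integer $s$, the space $C^s$ means $C^{s-1,1}$. We observe independent samples of size $n$ from $f$ and from $g$, and study
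$$R_n=\inf_{\hat\theta}\ \sup_{f,g\in\mathcal D}\ \mathbb E\,\big|\hat\theta-W_2^2(f,g)\big| .$$

### Previous results

Without smoothness, the minimax rate for $W_2^2$ in dimension $d\ge5$ is $n^{-2/d}$ up to logarithms (Chizat et al. [4], Manole and Niles-Weed [14]). Niles-Weed and Rigollet [16] and Kato and Wang [7] treat the unsquared distance in that setting.

For smooth densities, Niles-Weed and Berthet [15] showed that estimating a density under $W_2$ loss has rate $n^{-(1+s)/(d+2s)}$. Liang [11] showed that estimating the number $W_1(f,g)$ has this same rate, up to a logarithm. His result covers a family of integral probability metrics, to which $W_2$ does not belong.

The best known bound on $R_n$ is due to Manole, Balakrishnan, Niles-Weed and Wasserman [13]. Their plug-in estimators give
$$R_n\lesssim n^{-2(1+s)/(d+2s)}+n^{-1/2},\tag{1}$$
and are asymptotically normal and efficient when $d<4+2s$. I know of no earlier lower bound for $R_n$ beyond the parametric one. Since (1) settles $d\le4$, **we assume $d\ge5$ throughout.**

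### New results

Put
$$\rho_2=\frac{4(1+s)}{d+4s},\qquad \rho_3=\frac{3(2+3s)}{2d+6s},\qquad \rho_*=\frac{2(1+s)^2}{d+2s},\qquad \rho=\min\{\tfrac12,\rho_2,\rho_3,\rho_*\}.$$

**Theorem 1.** There are $c,C>0$, depending only on $d,s,M$, such that for all large $n$:

- (a) $R_n\le Cn^{-\rho}$.
- (b) If $\rho\in\{\frac12,\rho_2,\rho_3\}$, then $R_n\ge cn^{-\rho}$.
- (c) If $\rho=\rho_*$, then $R_n\ge cn^{-\rho}(\log n)^{\rho-2-2s}$.

Each of $\rho_2,\rho_3,\rho_*$ strictly exceeds the exponent $2(1+s)/(d+2s)$ in (1). All four regimes occur. For example, when $d=30$:

| $s$ | exponent in (1) | minimax exponent |
|---|---|---|
| $1/2$ | $3/31$ | $\rho_*=9/62$ |
| $1$ | $1/8$ | $\rho_3=5/22$ |
| $2$ | $3/17$ | $\rho_2=6/19$ |
| $6$ | $1/3$ | $1/2$ |

**Theorem 2.** Let $d^*=\min\{8+4s,\ 6+6s,\ 4+6s+4s^2\}$. Then $R_n=O(n^{-1/2})$ if and only if $d\le d^*$. If $d<d^*$, there is an estimator such that, for all $f,g\in\mathcal D$,
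$$\sqrt n\,\big(\hat\theta-W_2^2(f,g)\big)\Rightarrow N\big(0,\ 4\operatorname{Var}_f\phi+4\operatorname{Var}_g\psi\big).$$
Here $\phi,\psi$ are the Kantorovich potentials for half the squared distance.

The limiting variance is the efficiency bound of [13].

**Corollary 3.**

- (i) The unsquared distance $W_2$ can be estimated uniformly over $\mathcal D^2$ at rate $n^{-\rho/2}$. This rate is minimax when $\rho=\rho_2$.
- (ii) For small fixed $w_0>0$, Theorem 1 holds for estimating $W_2$ over pairs with $W_2\ge w_0$.
- (iii) For $s\le1$, Theorem 1 holds on $[0,1]^d$ with the Euclidean cost.

By (i), when $d>4+2s$, estimating $W_2$ is polynomially easier than estimating a density under $W_2$. This is the opposite of Liang's conclusion for $W_1$. I do not determine the exact logarithmic factor in Theorem 1(c).

### Method

The lower bounds use Liang's idea [11], which builds on Lepski, Nemirovski and Spokoiny [10]. One puts independent moment-matching priors on many disjoint bumps over which the functional is additive. Liang obtains additivity from a wavelet formula for the metric. We obtain it from radial bumps.

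Priors that first differ in their second or third moment give $\rho_2$ or $\rho_3$. For $\rho_*$, we give $f$ and $g$ a common fine oscillation. The bump then shifts the two oscillations in and out of phase. Priors with about $\log n$ matching moments hide which case holds.

The estimator corrects a pilot estimate by a truncated Taylor series, in the tradition of [1, 2, 8, 17], with independent batches as in [9]. The new ingredient is a bound, scale by scale, on all derivatives of the transport cost. It starts from the linearized Monge–Ampère equation, as used for example in [12].

## 2. Standard facts

Constants in $\lesssim$ and $\asymp$ depend only on $d,s,M$ and on fixed orders of differentiation and integrability. We take $n$ large. Write $p=(f,g)$ and $F(p)=\frac12W_2^2(f,g)$. Operators act on pairs componentwise, and $\langle\cdot,\cdot\rangle$ is the sum of the two integral pairings. Fix $0<\alpha<\min(s,1)$.

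**(T) Transport on the torus** ([3, 5]; see also [13, §2.2]). Let $f,g$ be positive $C^\alpha$ densities. There is a unique periodic mean-zero function $\phi$ such that $|x|^2/2-\phi$ is convex and $T=x-\nabla\phi$ pushes $f$ to $g$. The map $T$ is an optimal map and a diffeomorphism, and
$$g(T)\det\nabla T=f,\qquad \|\phi\|_{C^{2,\alpha}}\le C,\qquad C^{-1}I\le\nabla T\le CI .$$
The constant depends only on $d,\alpha$ and the lower bounds and $C^\alpha$ norms of $f,g$. If $f,g$ are smooth, so is $\phi$.

Let $\psi$ be the corresponding function for $(g,f)$. Up to additive constants, $\Phi(p)=(\phi,\psi)$ solves the Kantorovich dual problem. Hence
$$\langle\Phi(p),p'-p\rangle\le F(p')-F(p)\le\langle\Phi(p'),p'-p\rangle.\tag{2}$$

**(E) Elliptic estimate** ([6, Ch. 7]). Let $A$ be a symmetric, uniformly elliptic $C^\alpha$ matrix field on $\mathbb T^d$, and let $2\le r<\infty$. If $\operatorname{div}(A\nabla w)=\operatorname{div}\Theta$, then $\|\nabla w\|_r\le C\|\Theta\|_r$. The constant depends only on $d,r,\alpha$, the ellipticity constant and $\|A\|_{C^\alpha}$.

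We also use classical Schauder estimates.

## 3. Lower bounds

### 3.1 An additive family

Take $N\asymp\ell^{-d}$ disjoint balls $B_j$ of radius $\ell\le1/8$, with centres $x_j$. On $B_j$ use the volume coordinate $t=(|x-x_j|/\ell)^d\in[0,1]$.

Fix a smooth $\beta\ge0$ supported in $(0.1,0.9)$ and equal to $1$ on $[0.2,0.8]$. Let $\gamma$ be smooth and supported in $(0.4,0.6)$. For $z_1,\dots,z_N\in[0,a]$, set
$$g=1+\gamma'(t),\qquad f=g+z_j\beta'(t)\qquad\text{on }B_j,$$
and set $f=g=1$ outside the balls.

We always take $a=c_1\ell^s$ with $c_1$ small. Derivatives of $f-g$ of order $m$ are $O(a\ell^{-m})$, so interpolation gives $\|f-g\|_{C^s}\lesssim c_1$. Our choices of $\gamma$ will also make $\|g-1\|_{C^s}$ small. Thus $f,g\in\mathcal D$ and $f,g\ge1/2$.

Put $G_z(t)=t+\gamma(t)+z\beta(t)$ and $r(t)=t^{1/d}$. Consider the radial map $t\mapsto G_0^{-1}(G_{z_j}(t))$ on each $B_j$, extended by the identity. It is smooth and pushes $f$ to $g$. Its displacement is the gradient of a periodic function, and its Jacobian matrix is positive definite. By (T) it is optimal. Therefore
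$$W_2^2(f,g)=|B_1|\,\ell^2\sum_{j=1}^NJ_\gamma(z_j),\qquad J_\gamma(z)=\int_0^1\big[r(G_z^{-1}(u))-r(G_0^{-1}(u))\big]^2du .\tag{3}$$
On $[0,a]$ we have $0\le J_\gamma\lesssim a^2$.

### 3.2 Moment matching

Define the normalized finite difference
$$\Lambda_kJ=2^{-k}\sum_{i=0}^k(-1)^i\binom ki J(ia/k).$$

**Lemma 4.** Let $\tau=C_0n\ell^da^2$, where $C_0$ is a suitable constant. If $N\sum_{m\ge k}\tau^m/m!\le1/8$, then
$$R_n\ge c\,\ell^2|\Lambda_kJ_\gamma|-C\ell^{2+d/2}a^2.$$
The constants do not depend on $k$ or $\gamma$.

*Proof.* Define priors $\pi_0,\pi_1$ on $[0,a]$ as follows. With probability $1/2$, let $z=0$. Otherwise let $z=aI/k$, where $I$ is Binomial$(k,\frac12)$ conditioned to be even (for $\pi_0$) or odd (for $\pi_1$). Then $\int J\,d(\pi_0-\pi_1)=\Lambda_kJ$. In particular, the moments of order less than $k$ agree. Under hypothesis $e\in\{0,1\}$, draw the $z_j$ independently from $\pi_e$.

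The sample from $g$ has the same law under both hypotheses. Label each observation from $f$ by the ball containing it, if any. The law of these labels does not depend on the $z_j$. Given the labels, the data in different balls are independent.

Suppose $B_j$ contains $n_j$ points. Relative to $g$ conditioned on $B_j$, their likelihood ratio is
$$L_e=\int\prod_{i=1}^{n_j}\big(1+zb(X_i)\big)\,d\pi_e(z),\qquad b=\beta'(t)/g.$$
Under the reference law, $b$ has mean zero and variance $v\lesssim1$. The atom at zero gives $L_e\ge1/2$. So the squared Hellinger distance for this ball is at most
$$2\,\mathbb E(L_0-L_1)^2=2\sum_m\binom{n_j}{m}v^m(\Lambda_kz^m)^2\le2\sum_{m\ge k}\binom{n_j}m(va^2)^m .$$

Squared Hellinger distance is subadditive over products, and $\mathbb E\binom{n_j}m\le(n|B_j|)^m/m!$. Hence the two laws of the data have squared Hellinger distance at most $1/4$. Their total variation distance is at most $1/2$.

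By (3), the two prior means $m_0,m_1$ of $W_2^2$ differ by $N|B_1|\ell^2|\Lambda_kJ_\gamma|$. The prior standard deviations are $O(\ell^{2+d/2}a^2)$. Every estimator satisfies
$$\mathbb E_0|\hat\theta-m_0|+\mathbb E_1|\hat\theta-m_1|\ge|m_0-m_1|\,(1-\mathrm{TV}).$$
The triangle inequality finishes the proof. ∎

### 3.3 Proof of Theorem 1(b)

Take $\gamma=0$. Substituting $u=G_z(t)$ gives the fixed smooth function
$$J_0(z)=\int\big[r(t+z\beta)-r(t)\big]^2(1+z\beta')\,dt=z^2\!\int r'^2\beta^2+\frac{z^3}3\int r'r''\beta^3+O(z^4).$$
Here we used $\int r'^2\beta^2\beta'=-\frac23\int r'r''\beta^3$. Since $r'>0>r''$, both coefficients are nonzero. Hence $|\Lambda_kJ_0|\asymp a^k$ for $k=2,3$.

For $k\ge2$ define
$$\rho_k=\frac{k(2+ks)}{(k-1)d+2ks},\tag{4}$$
which agrees with the earlier definition for $k=2,3$.

For $k\in\{2,3\}$, take $\ell=n^{-k/((k-1)d+2ks)}$. Then $\tau\to0$ and $N\tau^k\lesssim c_1^{2k}$, so Lemma 4 applies. Its main term has order $\ell^{2+ks}=n^{-\rho_k}$. For $k=2$, the error term is negligible. For $k=3$, it is negligible if $d>2s$, which holds when $\rho_3\le1/2$.

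For the bound $n^{-1/2}$, fix $\ell$ and a small $z_0>0$ with $J_0'(z_0)\ne0$. Compare $z_j\equiv z_0$ with $z_j\equiv z_0+cn^{-1/2}$. The Kullback–Leibler divergence of the samples is $O(c^2)$, and the costs differ by order $n^{-1/2}$. Le Cam's two-point bound applies. ∎

### 3.4 Proof of Theorem 1(c)

Fix a nonzero smooth $\zeta$ supported in $(0.4,0.6)$. Set
$$\ell=\Big(\frac{\log n}n\Big)^{\frac1{d+2s}},\qquad k=\lceil3\log n\rceil,\qquad\epsilon=\frac a{\pi k},\qquad\eta=c_1(\ell\epsilon)^s,$$
$$\gamma(t)=\eta\epsilon\,\zeta(t)\sin(t/\epsilon).$$
Derivatives of $g-1$ of order $m$ are $O(\eta(\ell\epsilon)^{-m})$, so $\|g-1\|_{C^s}\lesssim c_1$. For small $c_1$ we have $e\tau\le\log n$. Thus $\sum_{m\ge k}\tau^m/m!\le e^{e\tau-k}\le n^{-2}$, and Lemma 4 applies.

Let $w(u)=r(G_0^{-1}(u))-r(u)$, which is supported in $[0.4,0.6]$. Since $\|\gamma\|_\infty\lesssim\eta\epsilon$ and $\|\gamma'\|_\infty\lesssim\eta$,
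$$w(u)=-\eta\epsilon\,\big[r'(u)\zeta(u)\sin(u/\epsilon)+O(\eta)\big].\tag{5}$$

Let $0\le z\le a$. For $u\in[0.3,0.7]$ we have $G_z^{-1}(u)=G_0^{-1}(u-z)$. For all other $u$, the integrand in (3) is the same as for $\gamma=0$. Expanding the square gives
$$J_\gamma(z)=S(z)-2\int w(u)w(u-z)\,du,$$
where
$$S(z)=J_0(z)+2\int w^2+2\int w(u)\big[2r(u)-r(u+z)-r(u-z)\big]du .$$

Each derivative of $S$ is bounded uniformly in $n$. Therefore $|\Lambda_kS|\le C_m(a/k)^m$ for every fixed $m\le k$. Since $\eta\gtrsim\epsilon^{1+s}$, choosing $m>4+2s$ gives $\Lambda_kS=o(\eta^2\epsilon^2)$.

At the points $z=ia/k=i\pi\epsilon$, formula (5) gives, uniformly in $0\le i\le k$,
$$2\int w(u)w(u-z)\,du=(-1)^i\eta^2\epsilon^2\Big[\int(r'\zeta)^2+o(1)\Big].$$
These signs match those in $\Lambda_k$, so $|\Lambda_kJ_\gamma|\asymp\eta^2\epsilon^2$. The main term of Lemma 4 thus has order
$$(\ell\epsilon)^{2+2s}\asymp n^{-\rho_*}(\log n)^{\rho_*-2-2s}.$$
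The error term has order $(\log n/n)^{1/2}\ell^{2+s}$. It is negligible because $\rho_*\le1/2$. ∎

## 4. Derivatives of the transport cost

Fix an integer $K\ge4(1+s)^2/s$, and note that $K>4+2s$. Put $q=2K$. For a pair $u$ of mean-zero functions, define
$$\|u\|_-=\|\nabla\Delta^{-1}u\|_{L^q}.$$
Integration by parts gives $|\langle u,H\rangle|\le\|u\|_-\|\nabla H\|_2$.

From now on, scales are powers of $1/2$. Fix a smooth even function $0\le\chi\le1$ that equals $1$ for $|\xi|\le1$ and $0$ for $|\xi|\ge2$. Let $P_\ell$ be the Fourier multiplier $\chi(\ell\xi)$. Let $Q_\ell=P_\ell-P_{2\ell}$, whose frequencies satisfy $1/(2\ell)\le|\xi|\le2/\ell$. The usual Littlewood–Paley bounds give, for $p\in\mathcal D^2$ and a constant $M'$,
$$\|P_\ell p\|_{C^\alpha}\le M',\qquad\|p-P_\ell p\|_\infty\lesssim\ell^s,\qquad\|Q_\ell p\|_-\lesssim\ell^{1+s}.$$

Let $\mathcal E_h$ be the space of pairs of real mean-zero trigonometric polynomials with frequencies $|\xi|\le2/h$. Let $\mathcal A_h$ be the set of pairs in $(1,1)+\mathcal E_h$ that are bounded below by $1/(2M)$ and have $C^\alpha$ norm at most $M'$. The set $\mathcal A_h$ is compact and convex, and it grows as $h$ decreases. For all $h$ below a fixed scale and all $p\in\mathcal D^2$, we have $P_hp\in\mathcal A_h$.

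We write $D$ for derivatives with respect to the pair of densities.

**Lemma 5.** The maps $F$ and $\Phi$ are smooth along finite-dimensional affine families of smooth positive densities, and
$$D^{k+1}F(p)[u_0,\dots,u_k]=\big\langle u_0,\ D^k\Phi(p)[u_1,\dots,u_k]\big\rangle.\tag{6}$$
If $h\le1$, $p\in\mathcal A_h$, $u_1,\dots,u_k\in\mathcal E_h$, $1\le k\le K$ and $m\ge0$, then
$$\big\|\nabla^{m+1}D^k\Phi(p)[u_1,\dots,u_k]\big\|_2\lesssim h^{1-k-m}\prod_{i=1}^k\|u_i\|_- .\tag{7}$$

*Proof.* By symmetry it suffices to treat $\phi$.

*Step 1: smoothness.* Write $\operatorname{adj}$ for the adjugate matrix. Piola's identity gives
$$(\operatorname{div}U)(T)\det\nabla T=\operatorname{div}\big(\operatorname{adj}(\nabla T)\,U(T)\big)$$
for any vector field $U$. It also shows that the derivative of $g(T)\det\nabla T$ in a direction $\dot T$ is $\operatorname{div}(A\dot T)$, where $A=g(T)\operatorname{adj}(\nabla T)$.

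By (T), the matrix $A$ is symmetric and uniformly elliptic. By Schauder theory, $\operatorname{div}(A\nabla\cdot)$ is invertible from mean-zero $C^{m+2,\alpha}$ to mean-zero $C^{m,\alpha}$. The implicit function theorem and the uniqueness in (T) give smoothness of $\phi$. Then (2) gives $DF=\Phi$, and (6) follows.

*Step 2: for $p\in\mathcal A_h$ and $j\ge1$,*
$$\|\nabla^jT\|_\infty\lesssim h^{1-j}.\tag{8}$$
Let $\Psi=|x|^2/2-\phi$. Fix $x_0$ and put
$$\tilde\Psi(y)=h^{-2}\big[\Psi(x_0+hy)-\Psi(x_0)-hT(x_0)\cdot y\big].$$
By (T), on the unit ball $\tilde\Psi$ is uniformly convex and bounded in $C^{2,\alpha}$. It solves
$$\log\det\nabla^2\tilde\Psi=\log\tilde f-\log\tilde g(\nabla\tilde\Psi),$$
where $\tilde f(y)=f(x_0+hy)$ and $\tilde g(y)=g(T(x_0)+hy)$. By Bernstein's inequality, each derivative of $\tilde f$ and $\tilde g$ is bounded uniformly in $h$. Differentiating the equation and iterating interior Schauder estimates bounds each derivative of $\tilde\Psi$ at $0$. This proves (8).

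*Step 3: induction.* Put
$$|w|_{m,r}=\sum_{j\le m}h^j\|\nabla^jw\|_r.$$
These norms satisfy Hölder's inequality for products, up to constants. By (8) and the Jacobian bounds, $|w\circ T|_{m,r}\lesssim|w|_{m,r}$ and $|A|_{m,\infty}\lesssim1$. Also $\|A\|_{C^\alpha}\lesssim1$. Differentiating the equation in (E) and inducting on $m$ gives, for $2\le r<\infty$,
$$\operatorname{div}(A\nabla w)=\operatorname{div}\Theta\quad\Longrightarrow\quad|\nabla w|_{m,r}\lesssim|\Theta|_{m,r}.\tag{9}$$

By homogeneity, assume $\|u_i\|_-=h$. Write $u_i=(\operatorname{div}U_i,\operatorname{div}\tilde U_i)$, where $(U_i,\tilde U_i)=\nabla\Delta^{-1}u_i$. Bernstein's inequality gives $|U_i|_{m,q}+|\tilde U_i|_{m,q}\lesssim h$.

Let $T_t$ be the optimal map for $(f_t,g_t)=p+\sum_it_iu_i$. For a nonempty set $I\subset\{1,\dots,k\}$, let $T_I=\big(\prod_{i\in I}\partial_{t_i}\big)T_t\big|_{t=0}$. This is the gradient of a periodic function. We claim that
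$$|T_I|_{m,\,q/|I|}\lesssim h\quad\text{for every }m.\tag{10}$$

Choose $i\in I$. By the identities in Step 1,
$$\operatorname{div}\Big(\operatorname{adj}(\nabla T_t)\big[g_t(T_t)\,\partial_{t_i}T_t+\tilde U_i(T_t)\big]\Big)=\operatorname{div}U_i.$$
Differentiate in the remaining variables of $I$ and set $t=0$. We obtain $\operatorname{div}(AT_I)=\operatorname{div}\Theta_I$. Apart from $U_i$, which appears only when $|I|=1$, each term of $\Theta_I$ is a product of:

- entries of $\nabla T$ and of matrices $\nabla T_J$; and
- either one factor $(\nabla^bg)(T)$ with $b+1$ factors $T_J$, or one factor $(\nabla^b\tilde U_j)(T)$ with $b$ factors $T_J$, for some $b\ge0$.

All the sets $J$ are proper subsets of $I$. Together with $\{j\}$, when it is present, they partition $I$.

Measure $T_J$ and $\nabla T_J$ with exponent $q/|J|$, the factor involving $\tilde U_j$ with exponent $q$, and the other factors with exponent $\infty$. By induction, $T_J$ has norm $O(h)$ and $\nabla T_J$ has norm $O(1)$. The factors $\nabla T$, $(\nabla^bg)(T)$ and $(\nabla^b\tilde U_j)(T)$ have norms $O(1)$, $O(h^{-b})$ and $O(h^{1-b})$ respectively.

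Hence $|\Theta_I|_{m,q/|I|}\lesssim h$, and (9) proves (10). Taking $I=\{1,\dots,k\}$ gives (7), since $q/k\ge2$. ∎

**Lemma 6.** For $p\in\mathcal D^2$ and small $h$,
$$|F(p)-F(P_hp)|\lesssim h^{2+2s},\qquad\|\Phi(p)-\Phi(P_hp)\|_2\lesssim h^{1+s}.$$

*Proof.* Apply (7) with $k=1$ along the segment from $P_{2\ell}p$ to $P_\ell p$. This gives
$$\big\|\nabla^{m+1}\big(\Phi(P_\ell p)-\Phi(P_{2\ell}p)\big)\big\|_2\lesssim\ell^{1+s-m}.$$
The bound and the uniqueness in (T) imply $\Phi(P_\ell p)\to\Phi(p)$ as $\ell\to0$. Take $m=0$, sum over $\ell<h$ and use Poincaré's inequality to get the second assertion.

Next take $m>1+s$ and sum from a fixed coarse scale, where (8) applies. We get $\|\nabla^{m+1}\Phi(P_\ell p)\|_2\lesssim\ell^{1+s-m}$. The frequency support of $Q_\ell$ gives
$$|\langle Q_\ell p,H\rangle|\lesssim\ell^{1+s+m}\|\nabla^{m+1}H\|_2 .\tag{11}$$
By (2), it follows that $|F(P_\ell p)-F(P_{2\ell}p)|\lesssim\ell^{2+2s}$. Summing over $\ell<h$ proves the first assertion. ∎

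## 5. The upper bound

### 5.1 The pilot estimate

Let $p\in\mathcal D^2$ be the true pair. Assume $n$ is even, discarding an observation from each sample if necessary. Choose dyadic scales
$$\lambda\asymp n^{-1/(d+2s)},\qquad\lambda^{1+s}\le\delta<2\lambda^{1+s}.$$
Then $\delta^{2+2s}\asymp n^{-\rho_*}$. Let $\mathcal L$ be the set of dyadic scales in $[\delta,\lambda]$. Put $\sigma_\ell=n^{-1/2}\ell^{1-d/2}$. We have $\sigma_\lambda\asymp\delta$, and $\ell^{1+s}\lesssim\sigma_\ell$ for $\ell\in\mathcal L$.

Let $\mu_0$ be the pair of empirical measures of the first halves of the two samples. Let $\hat p$ be the point of $\mathcal A_\lambda$ closest to $P_\lambda\mu_0$ in the strictly convex norm $\|\cdot\|_-$.

The kernel of $\nabla\Delta^{-1}P_\lambda$ has squared $L^2$ norm $O(\lambda^{2-d})$ and supremum $O(\lambda^{1-d})$. So at each point, $\nabla\Delta^{-1}P_\lambda(\mu_0-p)$ is a sum of independent centred terms with total variance $O(\delta^2)$. Each term is bounded by $C\lambda^{1-d}/n\lesssim\delta$. Rosenthal's inequality gives $\mathbb E\|P_\lambda(\mu_0-p)\|_-^q\lesssim\delta^q$.

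Since $P_\lambda p\in\mathcal A_\lambda$, projection at most doubles the error. Thus
$$Z:=1+\|P_\lambda p-\hat p\|_-/\delta\qquad\text{satisfies}\qquad\mathbb EZ^q\lesssim1.$$

Set $u_\lambda=P_\lambda p-\hat p$, and $u_\ell=Q_\ell p$ for $\delta\le\ell<\lambda$. Then
$$u:=\sum_{\ell\in\mathcal L}u_\ell=P_\delta p-\hat p,\qquad\|u_\ell\|_-\lesssim Z\ell^{1+s}.$$

### 5.2 Taylor expansion

Let $\boldsymbol\ell\in\mathcal L^k$ with $2\le k\le K$. Since $D^kF$ is symmetric, in definitions and estimates we list the entries in increasing order, $h=\ell_1\le\ell_2\le\dots\le\ell_k$. Define
$$B(\boldsymbol\ell)=h^{2+2s}\prod_{i\ge3}\frac{\ell_i^{1+s}}h,\qquad V(\boldsymbol\ell)=n^{-1/2}h\,\sigma_h\prod_{i\ge3}\frac{\sigma_{\ell_i}}h.$$
These will control the cost of omitting a Taylor term and the cost of estimating it, respectively.

**Lemma 7.** If $\bar p\in\mathcal A_{\ell_2}$, then
$$\big|D^kF(\bar p)[u_{\ell_1},\dots,u_{\ell_k}]\big|\lesssim Z^k\,\frac{\ell_1}{\ell_2}\,B(\boldsymbol\ell).$$

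*Proof.* Use (6) with $u_{\ell_1}$ in the outer slot, and use (7) at scale $\ell_2$. If $\ell_1=\ell_2$, take $m=0$.

Otherwise $\ell_1<\lambda$, so (11) applies. It gives the bound
$$CZ^k(\ell_1/\ell_2)^m\,\ell_2^{2-k}\prod_i\ell_i^{1+s}.$$
Take $m\ge2+s$ and use $\ell_2^{2-k}\le\ell_1^{2-k}$. ∎

**Lemma 8.**
$$\Big|F(p)-\sum_{k=0}^{K-1}\frac1{k!}D^kF(\hat p)[u,\dots,u]\Big|\lesssim Z^K\delta^{2+2s}.$$

*Proof.* By Lemma 6, we may replace $F(p)$ by $F(P_\delta p)$. Choose a dyadic $\kappa\asymp\lambda^{1+s/2}$. Write $u=v+w$, with $v=P_\kappa p-\hat p$ and $w=P_\delta p-P_\kappa p$.

First expand $F(P_\kappa p+w)$ in $w$ to degree $K-1$. The segment lies in $\mathcal A_\delta$, and $\|w\|_-\lesssim\kappa^{1+s}$. By Lemma 5 and the choice of $K$, the remainder is
$$\lesssim(\kappa^{1+s}/\delta)^K\asymp\lambda^{s(1+s)K/2}\lesssim\delta^{2+2s}.$$

Next expand each term $D^jF(\hat p+v)[w,\dots,w]$ in $v$ to degree $K-1-j$. The resulting polynomial terms add up to the Taylor polynomial in the statement. Each remainder is at most a constant times
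$$\sup_{\bar p\in\mathcal A_\kappa}\ \sum_{\boldsymbol\ell\in\mathcal L^K}\big|D^KF(\bar p)[u_{\ell_1},\dots,u_{\ell_K}]\big| .$$

For tuples with $\ell_2\le\kappa$, Lemma 7 applies. Since $\sum_{\ell\in\mathcal L}\ell^{1+s}\lesssim\delta$ and $K>4+2s$, these tuples contribute
$$\lesssim Z^K\sum_{h\in\mathcal L}h^{2+2s}(\delta/h)^{K-2}\lesssim Z^K\delta^{2+2s}.$$
For tuples with $\ell_2>\kappa$, apply Lemma 5 at scale $\kappa$ with $m=0$. These contribute
$$\lesssim Z^K(\delta/\kappa)^K\asymp Z^K\lambda^{sK/2}\lesssim Z^K\delta^{2+2s}.\qquad∎$$

### 5.3 The estimator

Let $\mu$ be the pair of empirical measures of the second halves of the samples. Split these halves into $K$ disjoint batches of size $\asymp n$, with empirical pairs $\mu_1,\dots,\mu_K$. Set
$$\hat u_{i,\lambda}=P_\lambda\mu_i-\hat p,\qquad\hat u_{i,\ell}=Q_\ell\mu_i\quad(\ell<\lambda).$$
Define
$$\hat F=F(\hat p)+\langle\Phi(\hat p),P_\delta\mu-\hat p\rangle+\sum_{k=2}^{K-1}\frac1{k!}\sum_{\substack{\boldsymbol\ell\in\mathcal L^k\\V(\boldsymbol\ell)\le B(\boldsymbol\ell)}}D^kF(\hat p)[\hat u_{1,\ell_1},\dots,\hat u_{k,\ell_k}].$$
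The inner sum runs over all such tuples, not only the increasing ones.

**Lemma 9.** Given $\mu_0$, the root mean square of
$$D^kF(\hat p)[\hat u_{1,\ell_1},\dots,\hat u_{k,\ell_k}]-D^kF(\hat p)[u_{\ell_1},\dots,u_{\ell_k}]$$
is at most $CZ^k\big[(\ell_1/\ell_2)V(\boldsymbol\ell)+\delta n^{-1/2}\big]$.

*Proof.* The errors $\xi_i=\hat u_{i,\ell_i}-u_{\ell_i}\in\mathcal E_{\ell_i}$ are independent and centred. Let $G_i$ be independent standard Gaussian vectors in $(\mathcal E_{\ell_i},\|\cdot\|_2)$. Put $\omega_i=\ell_i$ if $\ell_i<\lambda$, and $\omega_i=1$ otherwise. Since $f,g\le M$, every pair $H$ satisfies
$$\mathbb E\langle\xi_i,H\rangle^2\lesssim n^{-1}\mathbb E\langle G_i,H\rangle^2,\qquad\mathbb E\langle\xi_i,H\rangle^2\lesssim n^{-1}\omega_i^2\|\nabla H\|_2^2.\tag{12}$$
The pointwise variance of $\nabla\Delta^{-1}G_i$ is $O(\ell_i^{2-d})$. Hence $\mathbb E\|n^{-1/2}G_i\|_-^2\lesssim\sigma_{\ell_i}^2$.

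By multilinearity, the difference in the lemma is a sum over nonempty sets $S\subset\{1,\dots,k\}$. The term for $S$ has $\xi_i$ in the slots $i\in S$ and $u_{\ell_i}$ in the others. Fix $S$ and let $j=\min S$.

Apply the first inequality in (12) one slot at a time, conditioning on the other slots. It lets us replace $\xi_i$ by $n^{-1/2}G_i$ for each $i\in S\setminus\{j\}$, at the cost of a constant in the second moment. Now put $\xi_j$ in the outer slot of (6). The second inequality in (12), together with (7) at scale $h=\ell_1$, bounds the root mean square by
$$CZ^kn^{-1/2}\,\omega_j\,h^{2-k}\prod_{i\in S\setminus\{j\}}\sigma_{\ell_i}\prod_{i\notin S}\ell_i^{1+s}.\tag{13}$$

Suppose $\ell_j=\lambda$. Then all slots in $S$ have scale $\lambda$, so each of the $k-1$ factors in the two products is $O(\delta)$. Since $h\ge\delta$, the bound (13) is $O(Z^k\delta n^{-1/2})$.

Suppose $\ell_j<\lambda$, so that $\omega_j=\ell_j$. Then (13) is at most
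$$CZ^kn^{-1/2}h^{3-k}\prod_{i\ge2}\sigma_{\ell_i}.$$
For $j=1$, this follows from $\ell^{1+s}\lesssim\sigma_\ell$. For $j>1$, we have $1\notin S$, and we first use $\ell_jh^{1+s}\le h\ell_j^{1+s}$. Finally, $\sigma_{\ell_2}\le(\ell_1/\ell_2)\sigma_h$ because $d\ge4$. ∎

### 5.4 Summing over scales

Put $\bar\rho=\min\{\rho_2,\rho_3,\rho_*\}$.

**Lemma 10.** For $2\le k<K$,
$$\sum_{\boldsymbol\ell\in\mathcal L^k}\frac{\ell_1}{\ell_2}\min\{B(\boldsymbol\ell),V(\boldsymbol\ell)\}\lesssim n^{-\bar\rho}.$$

*Proof.* Neither $B$ nor $V$ depends on $\ell_2$, so the sum over $\ell_2$ contributes only a constant. For $a,b>0$ we use the geometric-series bound
$$\sum_{t\in2^{\mathbb Z}}\min(Xt^a,Yt^{-b})\lesssim X^{b/(a+b)}Y^{a/(a+b)}.\tag{14}$$

*Case $k=2$.* Here $B=h^{2+2s}$ and $V=n^{-1}h^{2-d/2}$. Since $d>4$, (14) gives $n^{-\rho_2}$.

*Case $k=3$.* Put $t=h\ell_3$ and $r=h/\ell_3\le1$. Then
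$$B=r^{s/2}t^{1+3s/2},\qquad V=n^{-3/2}t^{1-d/2}.$$
By (14), the sum over $t$ is $O(r^cn^{-\rho_3})$ for some $c>0$. The sum over dyadic $r\le1$ converges.

*Case $k\ge4$.* There are $O((\log n)^k)$ tuples. It therefore suffices to bound each term with a fixed exponent strictly greater than $\bar\rho$.

Put $\bar d=d+2s$. Write $h=\lambda^{1+z}$ and $\prod_{i\ge3}(\ell_i/\lambda)=\lambda^y$. The point $(z,y)$ lies in the triangle
$$0\le z\le s,\qquad0\le y\le(k-2)z.$$
We have $B=\lambda^b$ and $V\asymp\lambda^v$, where
$$b=(2+2s)(1+z)+(k-2)(s-z)+(1+s)y,$$
$$v=\bar d-(\tfrac d2-2)(1+z)+(k-2)(s-z)-(\tfrac d2-1)y.$$

We must show that $E=\max(b,v)/\bar d$ exceeds $\bar\rho$ on this compact triangle. The line $b=v$ cuts the triangle into at most two polygons, on each of which $E$ is affine. So the minimum is attained on the boundary of the triangle, which we check in four parts.

1. **$y=0$, $z<s$.** Here $E$ strictly exceeds its value for $k=2$, which is at least $\rho_2$.

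2. **$z=s$, $y>0$.** Here $E\ge b/\bar d>\rho_*$.

3. **$(z,y)=(s,0)$.** The same two comparisons give $E\ge\max(\rho_2,\rho_*)$. This exceeds $\bar\rho$ if $\rho_2\ne\rho_*$. If $\rho_2=\rho_*$, then $(1-s)d=4s^2$, which forces $s>1/2$ because $d\ge5$. Then $(2-s)d>3(1-s)d=12s^2$, which is equivalent to $\rho_3<\rho_2$. So again $E>\bar\rho$.

4. **$y=(k-2)z$.** Here
$$b=(2+ks)(1+z),\qquad v=\tfrac{k\bar d}2-\big(\tfrac{(k-1)d}2-2\big)(1+z).$$
The first increases in $z$ and the second decreases. Equating them gives $E\ge\rho_k$, with $\rho_k$ as in (4).

It remains to show that $\rho_k>\min(\rho_3,\rho_*)$ for $k\ge4$. With $c_k=k(2+ks)/(k-1)$, we have
$$\frac1{\rho_k}=\frac d{c_k}+\frac{2s}{2+ks},\qquad c_k-c_3=\frac{(k-3)\big((2k-3)s-2\big)}{2(k-1)}.$$
Thus $\rho_k>\rho_3$ when $s\ge2/5$.

Now let $s<2/5$. The inequality $\rho_k>\rho_*$ is equivalent to
$$\bar d\,\big[(k-4)s-2s^2\big]+2(1+s)^2d/k>0.$$
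For $k\ge5$, both terms are positive. For $k=4$, it follows from $2s^2\bar d<0.32(d+0.8)<d/2$. ∎

## 6. Completion of the proofs

**Theorem 1(a).** The error in the linear term of $\hat F$ is $\langle P_\delta\Phi(\hat p),\mu-p\rangle$.

Lemma 5 with $k=1$ and Lemma 6 give $\|\Phi(\hat p)-\Phi(p)\|_2\lesssim Z\delta$. By (T), we also have $\|(I-P_\delta)\Phi(\hat p)\|_2\lesssim\delta$. So the linear error differs from $\langle\Phi(p),\mu-p\rangle$ by a term with conditional root mean square $O(Z\delta n^{-1/2})$.

Use Lemma 8 for the Taylor remainder, Lemma 7 for the omitted terms and Lemma 9 for the retained terms. Sum with Lemma 10 and take expectations. Uniformly over $p\in\mathcal D^2$,
$$\mathbb E\,\big|\hat F-F(p)-\langle\Phi(p),\mu-p\rangle\big|\lesssim n^{-\bar\rho}+n^{-1/2}\delta(\log n)^K.\tag{15}$$
Since $\Phi(p)$ is uniformly bounded, $2\hat F$ has risk $O(n^{-\bar\rho}+n^{-1/2})=O(n^{-\rho})$. ∎

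**Theorem 2.** The conditions $\rho_2\ge\frac12$, $\rho_3\ge\frac12$ and $\rho_*\ge\frac12$ are equivalent to $d\le8+4s$, $d\le6+6s$ and $d\le4+6s+4s^2$, respectively. So the first assertion follows from Theorem 1.

If $d<d^*$, the right side of (15) is $o(n^{-1/2})$. Let $\hat F'$ be the estimator with the two halves of the data exchanged, and set $\hat\theta=\hat F+\hat F'$. Writing $X_i\sim f$ and $Y_i\sim g$ for the observations,
$$\hat\theta-W_2^2(f,g)=\frac2n\sum_{i=1}^n\big[\phi(X_i)-\mathbb E\phi(X_i)+\psi(Y_i)-\mathbb E\psi(Y_i)\big]+o_{L^1}(n^{-1/2}).$$
The central limit theorem finishes the proof. ∎

**Corollary 3.** For the upper bounds in (i) and (ii), use
$$\Big|\sqrt{\hat\theta_+}-W_2\Big|\le\min\big\{|\hat\theta-W_2^2|^{1/2},\ |\hat\theta-W_2^2|/W_2\big\}.$$

For the lower bound in (i), all pairs used in §3.3 with $k=2$ satisfy $W_2\le Cn^{-\rho_2/2}$. Clip an estimator $\hat W$ to $[0,Cn^{-\rho_2/2}]$. On these pairs,
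$$|\hat W^2-W_2^2|\lesssim n^{-\rho_2/2}|\hat W-W_2|.$$
The lower bound $n^{-\rho_2}$ for the left side gives the claim.

For the lower bound in (ii), reserve one ball of fixed radius, disjoint from the $B_j$, and place a fixed radial perturbation of $f$ in it. This adds a positive constant to (3) and leaves the rest of §3 unchanged. Squaring is Lipschitz on the bounded range of $W_2$, so the lower bounds transfer.

For (iii), the constructions of §3 work unchanged with balls inside the cube. For the upper bound, reflect each density by setting $\tilde f(x)=f(2|x_1|,\dots,2|x_d|)$ on $[-\frac12,\frac12]^d$. When $s\le1$, this is a periodic $C^s$ density. We can sample from it by halving each observation and attaching random signs.

The folding map from the torus to the cube is 2-Lipschitz. Conversely, every coupling on the cube lifts to the torus by using common signs. Hence $W_2(f,g)=2W_2(\tilde f,\tilde g)$, and Theorem 1(a) applies. ∎

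## References

1. P. Bickel, Y. Ritov. Estimating integrated squared density derivatives: sharp best order of convergence estimates. *Sankhyā A* 50 (1988).
2. L. Birgé, P. Massart. Estimation of integral functionals of a density. *Ann. Statist.* 23 (1995).
3. L. Caffarelli. The regularity of mappings with a convex potential. *J. Amer. Math. Soc.* 5 (1992).
4. L. Chizat, P. Roussillon, F. Léger, F.-X. Vialard, G. Peyré. Faster Wasserstein distance estimation with the Sinkhorn divergence. *NeurIPS* (2020).
5. D. Cordero-Erausquin. Sur le transport de mesures périodiques. *C. R. Acad. Sci. Paris* 329 (1999).
6. M. Giaquinta, L. Martinazzi. *An Introduction to the Regularity Theory for Elliptic Systems, Harmonic Maps and Minimal Graphs*, 2nd ed. (2012).
7. K. Kato, B. Wang. Minimax rates for estimating optimal transport distances with vanishing separation. arXiv:2611.37713 (2026).
8. G. Kerkyacharian, D. Picard. Estimating nonquadratic functionals of a density using Haar wavelets. *Ann. Statist.* 24 (1996).
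9. V. Koltchinskii, M. Li. Functional estimation in high-dimensional and infinite-dimensional models. arXiv preprint (2023).
10. O. Lepski, A. Nemirovski, V. Spokoiny. On estimation of the $L_r$ norm of a regression function. *Probab. Theory Related Fields* 113 (1999).
11. T. Liang. Estimating certain integral probability metric (IPM) is as hard as estimating under the IPM. arXiv preprint (2019).
12. G. Loeper. On the regularity of the polar factorization for time dependent maps. *Calc. Var. PDE* 22 (2005).
13. T. Manole, S. Balakrishnan, J. Niles-Weed, L. Wasserman. Plugin estimation of smooth optimal transport maps. *Ann. Statist.* 52 (2024), 966–998.
14. T. Manole, J. Niles-Weed. Sharp convergence rates for empirical optimal transport with smooth costs. *Ann. Appl. Probab.* 34 (2024), 1108–1135.
15. J. Niles-Weed, Q. Berthet. Minimax estimation of smooth densities in Wasserstein distance. *Ann. Statist.* 50 (2022), 1519–1540.
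16. J. Niles-Weed, P. Rigollet. Estimation of Wasserstein distances in the spiked transport model. *Bernoulli* 28 (2022).
17. J. Robins, L. Li, E. Tchetgen, A. van der Vaart. Higher order influence functions and minimax estimation of nonlinear functionals. *IMS Collections* 2 (2008).
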